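\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,thm-restate,tcolorbox,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\crs}{\operatorname{cr}}
\newcommand{\Ex}{\mathbb{E}}

\title{Shorter Topological Decompositions of Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this article, we improve the known bounds for cutting a surface along a graph of prescribed shape. Given a graph with $n$ edges cellularly embedded on a non-orientable surface of genus $g$, we compute in $O(gn)$ time a canonical system of loops in which every loop crosses every edge at most $4$ times. Fuladi, Hubard and de Mesmay had obtained $30$ crossings in polynomial time. Our bounds match those known for orientable surfaces, and the running time is optimal in the worst case. We also treat arbitrary shapes: any two graphs embedded on a surface of Euler genus $g$, orientable or not, can be superimposed by a homeomorphism so that every pair of edges crosses at most $2^{O(\sqrt{\log g})}$ times. The previous bound was $O(g)$. This establishes Negami's conjecture on joint crossing numbers up to a factor $g^{o(1)}$.
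\end{abstract}

\section{Introduction}

\subparagraph*{Decompositions of prescribed shape.}
Many algorithms for a graph $G$ embedded on a surface begin by cutting the surface into a disk along a second graph. The size of the resulting planar instance depends on how often the two graphs cross. When two surfaces are to be compared, the second graph must moreover have a shape that is fixed in advance, the usual choice being a \emph{canonical system of loops}. For an orientable surface of genus $g$ and a graph with $n$ edges, Lazarus, Pocchiola, Vegter and Verroust~\cite{LPVV} compute such a system in $O(gn)$ time, with each loop crossing each edge at most four times.

For non-orientable surfaces, a constant bound was first obtained by Fuladi, Hubard and de Mesmay~\cite{FHM}, whose main theorem gives $30$ crossings in polynomial time. Bulavka, Colin de Verdi\`ere and Fuladi~\cite{BCF} later reached a running time of $O(gn)$, but for a different, non-canonical, system of loops and with $100$ crossings.

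The same question makes sense for every shape. The \emph{joint crossing number} of two graphs $G_1,G_2$ embedded on a closed surface $S$ is the least number of crossings between $h(G_1)$ and $G_2$, where $h$ ranges over the homeomorphisms of $S$ that make them transverse. Negami~\cite{Negami} bounded it by $O(g|E(G_1)||E(G_2)|)$, with a proof that was repaired in the non-orientable case in~\cite{FHM}, and he conjectured that the genus plays no role.

\begin{conjecture}\label{conj}
The joint crossing number of $G_1$ and $G_2$ is $O(|E(G_1)||E(G_2)|)$, with a constant that does not depend on the surface.
\end{conjecture}

Matou\v{s}ek, Sedgwick, Tancer and Wagner~\cite{MSTW} proved a bound of this form for curves on a sphere with holes, and a polynomial bound on all surfaces. For decompositions whose shape is not prescribed, Parlier~\cite{Parlier} recently showed that closed hyperbolic surfaces of genus $g$ have pants decompositions of total length $O((g\log g)^{3/2})$. To our knowledge, no bound sublinear in $g$ was known in Negami's problem.

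\subparagraph*{Our results.}
We first replace the factor $g$ by a subpolynomial one. The bound holds for each pair of edges separately, so it applies to the stronger form of the conjecture considered in~\cite{FHM}.

\begin{restatable}{theorem}{joint}\label{T:joint}
Let $G_1$ and $G_2$ be graphs embedded on a closed surface $S$, orientable or not, of Euler genus $g\geq2$. There is a homeomorphism $h$ of $S$ such that $h(G_1)$ is transverse to $G_2$ and each edge of $h(G_1)$ crosses each edge of $G_2$ at most $2^{O(\sqrt{\log g})}$ times. Hence the joint crossing number is at most $2^{O(\sqrt{\log g})}|E(G_1)||E(G_2)|$.
\end{restatable}

For canonical systems of loops, our second theorem improves both the constant and the running time in the main theorem of~\cite{FHM}, bringing them down to their orientable values.

\begin{restatable}{theorem}{canonical}\label{T:canonical}
Let $G$ be a graph with $n$ edges cellularly embedded on a closed non-orientable surface $N$ of genus $g$, and let $p$ be a point of $N\setminus G$. One can compute in $O(gn)$ time a non-orientable canonical system of loops based at $p$ in which each loop crosses each edge of $G$ at most $4$ times.
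\end{restatable}

The running time is optimal in the worst case, and the best possible constant lies between $2$ and $4$ (Remark~\ref{R:lower}). We do not determine that constant, and Conjecture~\ref{conj} itself remains open.

\subparagraph*{Main ideas and proof techniques.}
As in~\cite{Negami,FHM}, we remove a neighborhood of a spanning tree, so that the edges become disjoint arcs on a surface with one boundary component.

For Theorem~\ref{T:joint}, we divide the boundary into about $\sqrt s$ windows. Some pair of windows is joined by a fraction $1/s$ of the arcs. If these arcs carry enough genus, they span a subsurface that contains about $1/s$ of the genus and meets about $1/\sqrt s$ of the arcs. If they do not, they give rise to a subsurface with a simpler structure, which we call \emph{tame}, and within a tame subsurface this second case cannot recur. We extract $s$ such blocks from each of the two surfaces and match them at random. Two given arcs then share $O(1)$ blocks of the first kind in expectation, and we recurse in the blocks. To spread the arcs evenly among the blocks we use the reweighting technique of Chazelle and Welzl~\cite{CW}.

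For Theorem~\ref{T:canonical}, we peel off one cross-cap at a time and let the new loop follow the current boundary, in the manner of the cut-and-paste algorithm of~\cite{LPVV}. The difficulty is to keep the rest of the surface non-orientable without subdividing the edges again and again. We use a version of the concatenation move of Schaefer and \v{S}tefankovi\v{c}~\cite{SS}, and we gather the subdivided edges along an orienting arc, much as their dragging move does. The new points are that only separating arcs ever need to be crossed, that both halves of a crossed arc are orienting and so are never cut again, and that each loop can be routed so as to meet one of the two halves only once. In contrast with~\cite{FHM}, we neither add an orienting curve beforehand nor use the theory of sorting by reversals.

\subparagraph*{Outline.}
Section~\ref{S:pre} collects definitions and the results that we quote. Theorem~\ref{T:joint} is proved in Section~\ref{S:joint} and Theorem~\ref{T:canonical} in Section~\ref{S:canonical}. These two sections are independent.

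\section{Preliminaries}\label{S:pre}

We refer to~\cite{MT} for background. Surfaces are compact, all objects are piecewise linear and in general position, and logarithms are in base $2$. The \emph{genus} counts handles on an orientable surface and cross-caps on a non-orientable one.

\subparagraph*{Arc systems.}
An \emph{arc} on a connected surface $F$ is a simple path that meets $\partial F$ exactly in its two endpoints, called its \emph{feet}. An \emph{arc system} is a finite set of disjoint arcs. It \emph{fills} $F$ if it cuts $F$ into disks, and it is a \emph{basis} if it cuts $F$ into a single disk. Every arc system can be enlarged to a filling one, and every filling system contains a basis. If $G$ is cellularly embedded on a closed surface and we remove an open regular neighborhood of a spanning tree, the other edges form a filling arc system on a surface with connected boundary.

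For an arc system $X$, we write $F|X$ for the subsurface obtained by removing a thin open neighborhood of $\partial F\cup X$. It is a copy of $F$ cut along $X$, and $\chi(F|X)=\chi(F)+|X|$. Each of its components has a boundary, so it is connected whenever its boundary is.

An arc with both feet on one boundary component is \emph{one-sided} or \emph{two-sided} according to the closed curve obtained by closing it along that component. Cutting along a two-sided arc splits the component in two, and cutting along a one-sided arc does not. Cutting along an arc that joins two boundary components merges them. Two disjoint arcs \emph{interlace} if their feet alternate on a boundary component.

An arc is \emph{essential} if it does not cut off a disk, and two disjoint arcs are \emph{parallel} if they are opposite sides of a rectangle whose other sides lie in $\partial F$. By Euler's formula, the essential arcs of an arc system fall into at most $3|\chi(F)|+1$ parallel classes.

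\subparagraph*{Separating and orienting arcs.}
Suppose that $\partial F$ is connected. Collapsing it to a point gives a closed surface, and each arc defines a class in its first homology group $H$ over $\mathbb{Z}_2$. A filling system spans $H$. The intersection form on $H$ is non-degenerate. We have $a\cdot a=1$ exactly when the arc $a$ is one-sided, and for disjoint arcs $a\cdot b=1$ exactly when they interlace. An arc is \emph{separating} if its class is $0$, that is, if every closed curve crosses it an even number of times. A separating arc therefore interlaces no arc.

If $F$ is non-orientable of genus $r$, then $\dim H=r$, and there is a unique class $w$ with $w\cdot z=z\cdot z$ for all $z\in H$. It satisfies $w\ne0$ and $w\cdot w\equiv r\pmod 2$. An arc is \emph{orienting} if its class is $w$, that is, if the closed curves crossing it an odd number of times are exactly the one-sided ones. This happens if and only if cutting along the arc gives an orientable surface.

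\subparagraph*{Canonical systems of loops.}
On a closed non-orientable surface $N$ of genus $g$, a \emph{canonical system of loops} consists of $g$ simple one-sided loops, disjoint except for a common basepoint around which their ends read $a_1a_1a_2a_2\dots a_ga_g$, that cut $N$ into a disk. We build it as in~\cite{FHM}.

\begin{lemma}\label{L:lasso}
Let $\gamma_1,\dots,\gamma_g$ be disjoint one-sided simple closed curves on $N$ avoiding a point $p$. Let $\tau_i$ be a simple path from $p$ to $\gamma_i$, and assume that these paths are disjoint except at $p$ and meet the curves only at their last point. Then there is a canonical system of loops based at $p$ whose $i$th loop crosses each edge $e$ of a transverse graph $|e\cap\gamma_i|+2|e\cap\tau_i|$ times.
\end{lemma}

\begin{proof}
Delete a short interval of $\gamma_i$ around the end of $\tau_i$, and join the two loose ends to $p$ by parallel copies of $\tau_i$. This gives $g$ one-sided loops, each having consecutive ends at $p$. A regular neighborhood of their union has connected boundary and Euler characteristic $1-g$, so its complement is a disk.
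\end{proof}

\subparagraph*{Two results on untangling.}
The following statements are only used in Section~\ref{S:joint}.

\begin{theorem}[{\cite[Theorem~1.2]{MSTW}}]\label{T:MSTW}
Given two arc systems with $n_1$ and $n_2$ arcs on a connected surface, orientable or not, there is a homeomorphism fixing the boundary pointwise such that the image of the first system crosses the second $O((n_1+n_2)^4)$ times. The implied constant is absolute.
\end{theorem}

\begin{lemma}[{\cite[Proposition~5.5]{MSTW}; see also~\cite{FHM,BCF}}]\label{L:orienting}
For any graph cellularly embedded on a closed non-orientable surface, there is a simple closed curve that avoids the vertices, crosses each edge at most twice, and cuts the surface into a connected orientable surface. This curve is one-sided exactly when the genus is odd.
\end{lemma}

\section{Improving the bound of Negami}\label{S:joint}

This section is devoted to the following theorem.

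\joint*

\subsection{Surfaces of small complexity}

Let $A$ and $A'$ be arc systems on connected surfaces $F$ and $F'$. For a homeomorphism $\varphi\colon F\to F'$ and arcs $a\in A$, $a'\in A'$, put $\crs_\varphi(a,a')=|\varphi(a)\cap a'|$. Choose a representative in each parallel class of essential arcs of $A$ and of $A'$, and denote by $\bar a$ the representative of $a$.

\begin{lemma}\label{L:parallel}
Every homeomorphism $\varphi$ is isotopic to a homeomorphism $\psi$ such that $\crs_\psi(a,a')=\crs_\varphi(\bar a,\bar a')$ when $a$ and $a'$ are essential, and $\crs_\psi(a,a')=0$ otherwise.
\end{lemma}

\begin{proof}
The parallel classes of $A$ lie in disjoint rectangles. An isotopy of $F$ shrinks each rectangle to a thin strip along its representative, and each disk cut off by an inessential arc to a tiny half-disk at the boundary. Do the same in $F'$. The only crossings left are those inherited from the representatives.
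\end{proof}

\begin{lemma}\label{L:small}
Let $\theta\colon F\to F'$ be a homeomorphism sending no foot of $A$ to a foot of $A'$. There is a homeomorphism $\varphi$ that agrees with $\theta$ on $\partial F$ and satisfies $\crs_\varphi(a,a')=O((|\chi(F)|+1)^4)$ for all $a,a'$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{T:MSTW} to the representatives, and then Lemma~\ref{L:parallel}. We obtain $\psi$ with the required bound, whose restriction to $\partial F$ is isotopic to that of $\theta$. Attach collars to $F$ and $F'$ and prolong the arcs radially. On each boundary circle, $\theta\psi^{-1}$ preserves the orientation, so it has a lift to the universal cover that moves every point by less than a full turn. Interpolate linearly between $\psi$ and $\theta$ across the collar. Each end of $a$ then crosses each end of $a'$ at most once, which adds at most $4$ crossings per pair.
\end{proof}

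\subsection{Pieces and tame systems}

A \emph{system} $(F,A)$ is an oriented surface $F$ with connected boundary, together with an arc system $A$. A \emph{piece} is a subsurface $\Sigma$ with connected boundary that lies in the interior of $F$. The \emph{load} of $a\in A$ in $\Sigma$ is the number of components of $a\cap\Sigma$. These components make $\Sigma$ a system in its own right. Pieces of genus zero are always discarded and treated as empty.

Let $F$ have genus $k$. A \emph{family of handles} is an arc system $x_1,y_1,\dots,x_k,y_k$ for which there are disjoint closed intervals $L_1,\dots,L_k\subset\partial F$ such that
\begin{itemize}
\item the endpoints of $L_i$ are the feet of $y_i$, and
\item $x_i$ has one foot in $L_i$ and the other, its \emph{outer foot}, outside $L_1\cup\dots\cup L_k$.
\end{itemize}
Each pair $\{x_i,y_i\}$ is a \emph{handle}. Cutting along $y_i$ splits off a boundary component that runs along $L_i$, and cutting along $x_i$ merges it back, without affecting the other intervals. Thus cutting along any set of handles leaves a connected boundary, the remaining handles form a family of handles of the cut surface, and the whole family is a basis.

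A system is \emph{tame} if $A$ can be enlarged to an arc system containing a family of handles. It is \emph{complete} if $A$ contains a basis, which in the tame case we require to be a family of handles. Every system can be completed by adding arcs.

Let $W\subset\partial F$ consist of one or two disjoint closed intervals, and let $X\subseteq A$ have all its feet in $W$. Push $W$ slightly into $F$, and let $R(W,X)$ be a regular neighborhood of the graph formed by this copy of $W$ and the portions of the arcs of $X$ between their crossings with it. It consists of one or two disks with a band for each arc of $X$, and it is disjoint from $F|X$. An arc of $A$ meets it in at most two components, and misses it unless it has a foot in $W$.

\begin{lemma}\label{L:ribbon}
Let $I$ and $J$ be disjoint closed intervals of $\partial F$.
\begin{enumerate}[(a)]
\item If all feet of $X$ lie in $I$ and $F|X$ has connected boundary, then $R(I,X)$ is a piece of genus $|X|/2$. It is tame if $X$ is a union of handles whose intervals lie in $I$.
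\item If $X$ consists of $2\ell\geq2$ arcs from $I$ to $J$ and $F|X$ has connected boundary, then $R(I\cup J,X\setminus\{x\})$ is a piece of genus $\ell-1$ for some $x\in X$.
\item If $A$ contains handles $\{x_i,y_i\}$, $0\le i\le m$, with intervals in $I$ and outer feet in $J$, then $R(I\cup J,\{x_0,x_1,y_1,\dots,x_m,y_m\})$ is a tame piece of genus $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case it suffices to show that the boundary is connected, since the genus then follows from Euler's formula.

(a) A regular neighborhood of $\partial F\cup X$ has two boundary components, and $R(I,X)$ is obtained from it by cutting along an arc that joins them. The side of the disk that faces $\partial F$ is an interval of $\partial R(I,X)$, on which the arcs of $X$ have their feet in the same order as on $I$. Hence handles remain handles.

(b) Apply (a) to an interval containing $I$ and $J$, and cut the resulting piece across its disk between $I$ and $J$. We get $R(I\cup J,X)$, which therefore has two boundary components. It is connected, as $X\neq\emptyset$. Some band touches both boundary components: otherwise, consecutive corners around either disk would always lie on the same component, and by connectedness all corners would. Deleting this band merges the two components.

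(c) The surface $R(I\cup J,\{x_0\})$ is a disk. For $i=1,\dots,m$ in turn, adding the band of $y_i$ splits off a boundary component along $L_i$, and adding the band of $x_i$ merges it back. Tameness follows as in (a).
\end{proof}

\begin{lemma}\label{L:split}
A system of genus $k_1+k_2$ contains disjoint pieces of genera $k_1$ and $k_2$ in which all loads are at most $2$. They are tame if the system is.
\end{lemma}

\begin{proof}
Complete the system. By non-degeneracy, each arc of a basis interlaces another one. Cutting along two such arcs leaves a connected boundary, and the remaining arcs form a basis. Do this $k_1$ times, using handles in the tame case, and let $X$ be the set of arcs cut. Take $R(I,X)$ and $F|X$, where $I$ is the complement of a short interval that contains no foot and, in the tame case, avoids all the $L_i$.
\end{proof}

Arcs that do not interlace span no genus by themselves. The next lemma turns them into a tame piece.

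\begin{lemma}\label{L:tame}
Let $(F,A)$ be a system, $D\subseteq A$ a basis, and $Y\subseteq D$ a set of pairwise non-interlacing arcs. There is $Z\subseteq D\setminus Y$ with $|Z|=|Y|$ such that $F|(Y\cup Z)$ has connected boundary. Moreover, for each $k\le|Y|$ there is a tame piece of genus $k$, disjoint from $F|(Y\cup Z)$, in which all loads are at most $6$.
\end{lemma}

\begin{proof}
The surface $F_1=F|Y$ has $|Y|+1$ boundary components. Since $D\setminus Y$ cuts it into a disk, the arcs of $D\setminus Y$ form a connected graph on these components. Let $Z$ be a spanning tree of this graph. Then $F_2=F_1|Z$ has connected boundary.

Let $\gamma_1,\dots,\gamma_k$ be distinct boundary components of $F_1$, and let $E$ be the surface $F\setminus\operatorname{int}F_2$ cut along them. It is connected, because $F\setminus\operatorname{int}F_1$ and $F_1\setminus\operatorname{int}F_2$ are connected and are still glued along at least one curve. An arc of $A$ crosses $\gamma_1\cup\dots\cup\gamma_k$ at most twice, and has at most four components in $E$. Pick a point $p_i\in\gamma_i$ not on $A$, and let $p_i^+,p_i^-$ be its two copies in $\partial E$.

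The components of the arcs divide $E$ into regions. Take a spanning tree of the adjacency graph of these regions, and realize it by drawing a star in each region, with an extra branch to each point $p_i^\pm$. After pruning, we obtain a tree $K\subset E$ whose leaves are the $2k$ points $p_i^\pm$ and which crosses each component at most once. Let $\Sigma$ be a regular neighborhood in $F$ of $K\cup\gamma_1\cup\dots\cup\gamma_k$. All loads are at most $4+2$.

The boundary of $\Sigma$ is a single curve: it goes around $K$, and at each leaf $p_i^\pm$ it makes a detour along the corresponding side of $\gamma_i$. The graph has $2k$ independent cycles, so $\Sigma$ has genus $k$. Let $y_i$ be an arc across the band of $\Sigma$ around the branch of $K$ ending at $p_i^+$, close to that point. Let $x_i$ be an arc across the band around $\gamma_i$. Both can be taken disjoint from $A$. The feet of $y_i$ bound the detour at $p_i^+$, which we take as $L_i$. One foot of $x_i$ lies in $L_i$ and the other on the detour at $p_i^-$. These arcs form a family of handles.
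\end{proof}

\subsection{Decomposing a system into blocks}

\begin{lemma}\label{L:blocks}
Let $s,m\geq1$ be integers, and let $(F,A)$ be a complete system of genus at least $s(m+1)$ with $\log|A|\le\sqrt s$. There are pairwise disjoint pieces $\Lambda_1,\Theta_1,\dots,\Lambda_s,\Theta_s$ such that:
\begin{enumerate}[(i)]
\item the genera of $\Lambda_i$ and $\Theta_i$ add up to $m$, and all loads are at most $6$;
\item every $\Theta_i$ is tame, and if $(F,A)$ is tame then every $\Lambda_i$ is tame and every $\Theta_i$ is empty;
\item each arc of $A$ meets at most $25\sqrt s$ of the pieces $\Lambda_i$.
\end{enumerate}
\end{lemma}

We call the pair $(\Lambda_i,\Theta_i)$ the $i$th \emph{block}.

\begin{proof}
We construct surfaces $F=F_1\supset F_2\supset\dots\supset F_{s+1}$ with connected boundary. The surface $F_{i+1}$ is obtained by cutting $F_i$ along $2(m+1)$ arcs of the basis, and the $i$th block lies in $F_i\setminus F_{i+1}$. Each arc of $A$ that has not been cut along remains a single arc of $F_i$, and the remaining arcs of the basis form a basis of $F_i$.

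Consider step $i$. Put $j=s+1-i$ and $q=\lfloor\sqrt j\rfloor$. The genus of $F_i$ is at least $j(m+1)\geq q^2(m+1)$. Give weight $2^{d}$ to an arc of $A$ that meets exactly $d$ of the pieces $\Lambda_1,\dots,\Lambda_{i-1}$, and let $\omega$ be the total weight. Each foot on $\partial F_i$ receives the weight of its arc.

\textbf{The windows.} Walk once around $\partial F_i$, starting at a point that is not a foot and, in the tame case, lies outside the intervals of the handles. Mark a foot whenever the weight accumulated since the last mark, this foot included, exceeds $2\omega/q$. At most $q-1$ feet are marked. Together with the starting point, they divide $\partial F_i$ into at most $q$ open intervals, each of weight at most $2\omega/q\le4\omega/\sqrt j$. Shrink these slightly to closed intervals containing the same feet, and call them \emph{windows}.

\textbf{The system $(F,A)$ is tame.} Discard each handle whose interval or outer foot contains a marked foot. Each mark discards at most one handle, so at least $q^2(m+1)-(q-1)>q^2m$ handles remain. Hence there are windows $I,J$ and $m+1$ handles with intervals in $I$ and outer feet in $J$. We get a tame piece $\Lambda_i$ of genus $m$ from Lemma~\ref{L:ribbon}(c) if $I\ne J$, and from Lemma~\ref{L:ribbon}(a) applied to $m$ of these handles if $I=J$. Let $\Theta_i$ be empty, and cut along all $m+1$ handles to obtain $F_{i+1}$.

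\textbf{The system $(F,A)$ is not tame.} At least $2q^2(m+1)-(q-1)>q^2(2m+1)$ arcs of the basis have no marked foot. Hence there are windows $I,J$, possibly equal, and a set $X$ of $2m+2$ arcs of the basis going from $I$ to $J$. As long as two remaining arcs of $X$ interlace on the current boundary, cut along both. Let $X_0$ be the set of arcs cut in this way, and write $|X_0|=2\ell$. The boundary of $F_i|X_0$ is connected.

If $\ell=0$, let $\Lambda_i$ be empty. Otherwise we get a piece $\Lambda_i$ of genus $\ell-1$, from Lemma~\ref{L:ribbon}(b) if $I\neq J$, and from Lemma~\ref{L:ribbon}(a) applied to the first $\ell-1$ pairs if $I=J$. In $F_i|X_0$, no two arcs of $X\setminus X_0$ interlace. Let $Y$ consist of $m+1-\ell$ of them, and note that $m-\operatorname{genus}(\Lambda_i)\le|Y|$. Lemma~\ref{L:tame}, applied in $F_i|X_0$, provides a set $Z$ and a tame piece $\Theta_i$ of genus $m-\operatorname{genus}(\Lambda_i)$. Put $F_{i+1}=F_i|(X_0\cup Y\cup Z)$. We have cut along $2\ell+2(m+1-\ell)$ arcs, as required.

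Properties (i) and (ii) hold by construction. For (iii), an arc that meets $\Lambda_i$ has a foot in $I\cup J$, so step $i$ multiplies $\omega$ by at most $1+8/\sqrt j$. Since $\sum_{j\le s}1/\sqrt j\le2\sqrt s$, the final total weight is at most $|A|e^{16\sqrt s}\le2^{25\sqrt s}$. This also bounds the final weight of each arc.
\end{proof}

\subsection{Matching the blocks}

For a random variable $X$ with finitely many values, we use the Orlicz norm
\[
\|X\|=\inf\{\lambda>0:\Ex\,2^{|X|/\lambda}\le2\}.
\]
It satisfies the triangle inequality, it is monotone in $|X|$, and $\|X\|\le\max|X|$.

For real $k\geq0$ and $t\in\{0,1,2\}$, let $f_t(k)$ be the least integer $\lambda\geq1$ with the following property. For any two systems $(F,A)$ and $(F',A')$ of the same genus at most $k$, of which at most $t$ are not tame, there is a random orientation-preserving homeomorphism $\varphi\colon F\to F'$, taking finitely many values, such that $\|\crs_\varphi(a,a')\|\le\lambda$ for all $a,a'$. Put $f_{-1}=0$. Lemma~\ref{L:small} gives $f_t(k)=O((k+1)^4)$, and Lemma~\ref{L:parallel} gives $f_t(k)=1$ for $k<1$.

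\begin{lemma}\label{L:rec}
There is an absolute constant $C\geq1$ such that, for all $k\geq1$, $t\in\{0,1,2\}$ and integers $s\geq\log^2(6k)$,
\[
f_t(k)\le C\big(f_t(k/s)+s\,f_{t-1}(k/s)+s^6\big).
\]
\end{lemma}

\begin{proof}
Take two systems of genus $k'\le k$, of which at most $t$ are not tame. If $k'<2s$, Lemma~\ref{L:small} suffices. Otherwise put $m=\lfloor k'/s\rfloor-1\geq1$. Complete both systems. By Lemma~\ref{L:parallel}, we may keep only one arc in each parallel class of essential arcs, choosing the arcs of the bases as representatives, so that $|A|,|A'|\le6k$. Lemma~\ref{L:blocks} gives blocks $(\Lambda_i,\Theta_i)$ in $F$ and $(\Lambda'_i,\Theta'_i)$ in $F'$. Let $\pi$ be a uniformly random permutation of $\{1,\dots,s\}$.

\textbf{Pairing the pieces.} We match block $i$ of $F$ with block $\pi(i)$ of $F'$. Let $\ell$ and $\ell'$ be the genera of $\Lambda_i$ and $\Lambda'_{\pi(i)}$. If $\ell<\ell'$, use Lemma~\ref{L:split} to replace $\Lambda'_{\pi(i)}$ by pieces of genera $\ell$ and $\ell'-\ell$, and $\Theta_i$ by pieces of genera $\ell'-\ell$ and $m-\ell'$. Proceed symmetrically if $\ell>\ell'$. In all cases, the pieces of the two blocks now form pairs of equal genus at most $m\le k/s$: one \emph{main pair}, contained in $\Lambda_i$ and $\Lambda'_{\pi(i)}$, and at most two \emph{side pairs}. All loads are at most $12$.

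Pieces coming from a tame system are tame, so a main pair has at most $t$ members that are not tame. A non-empty side pair has a member contained in some $\Theta_i$ or $\Theta'_i$. This member is tame although its system is not, so the pair has at most $t-1$ members that are not tame. Given $\pi$, choose independently for each pair a random homeomorphism as in the definition of $f_t(k/s)$ for main pairs and of $f_{t-1}(k/s)$ for side pairs.

\textbf{The complement.} The complements of the pieces in $F$ and $F'$ are connected and oriented. They have the same genus $k'-sm<2s$ and the same number, at most $3s+1$, of boundary components. By the classification of surfaces, our homeomorphisms extend over them. We choose the extension with Lemma~\ref{L:small}, and call the resulting map $\varphi$. Fix $a\in A$ and $a'\in A'$. Each has at most $36s+1$ components outside the pieces, so they cross $O(s^6)$ times there.

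\textbf{The side pairs.} Given $\pi$, the number of crossings of $\varphi(a)$ with $a'$ in the side pairs is a sum of at most $2s\cdot144$ variables of norm at most $f_{t-1}(k/s)$. Its norm is thus at most $288s\,f_{t-1}(k/s)$ conditionally on each value of $\pi$, and hence also unconditionally.

\textbf{The main pairs.} Let $X_i$ be the number of crossings in the $i$th main pair, and put $\lambda=144f_t(k/s)$. Given $\pi$, the $X_i$ are independent and have norm at most $\lambda$. Moreover, $X_i=0$ unless $a$ meets $\Lambda_i$ and $a'$ meets $\Lambda'_{\pi(i)}$. Let $\nu$ be the number of such indices, and let $\sigma=25\sqrt s$. By Lemma~\ref{L:blocks}(iii), at most $\sigma^d/d!$ sets of $d$ indices are candidates, and each is sent by $\pi$ to indices met by $a'$ with probability at most $(\sigma/s)^d$. Therefore
\[
\Ex\,2^{\sum_iX_i/\lambda}\le\Ex\,2^\nu=\sum_{d\geq0}\Ex\binom{\nu}{d}\le\sum_{d\geq0}\frac{(\sigma^2/s)^d}{d!}=e^{625}.
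\]
Since $e^{625/1000}<2$, Jensen's inequality gives $\|\sum_iX_i\|\le1000\lambda$. Adding the three contributions proves the lemma.
\end{proof}

\begin{lemma}\label{L:systems}
For any two systems of the same genus $k$, there is an orientation-preserving homeomorphism $\varphi$ with $\crs_\varphi(a,a')\le2^{O(\sqrt{\log(k+2)})}$ for all $a,a'$.
\end{lemma}

\begin{proof}
We may assume $k\geq2$. Let $s$ be the least integer that is at least $2^{\sqrt{\log k}}$ and at least $\log^2(6k)$, so that $s=2^{O(\sqrt{\log k})}$. Put $u=f_2+sf_1+s^2f_0$. For $1\le x\le k$, Lemma~\ref{L:rec} gives
\[
u(x)\le2C\,u(x/s)+3Cs^8,
\]
while $u(x)\le3s^2$ for $x<1$. Starting from $k$, the argument drops below $1$ after at most $1+\sqrt{\log k}$ divisions by $s$. Thus $f_2(k)\le u(k)\le2^{O(\sqrt{\log k})}$.

By Lemma~\ref{L:parallel}, we may assume that each system has at most $6k$ arcs. For the random homeomorphism defining $f_2(k)$, Markov's inequality shows that a given pair crosses at least $f_2(k)\log(100k^2)$ times with probability at most $2/(100k^2)$. There are at most $36k^2$ pairs, so with positive probability no pair does.
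\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:joint}]
Add edges to make both graphs cellular. Let $D_i$ be a regular neighborhood of a spanning tree of $G_i$, let $F_i=S\setminus\operatorname{int}D_i$, and let $A_i$ be the arc system induced on $F_i$. We first find a homeomorphism $F_1\to F_2$ under which each pair of arcs crosses at most $2^{O(\sqrt{\log g})}$ times. If $S$ is orientable, this is Lemma~\ref{L:systems}.

Suppose that $S$ is non-orientable. Lemma~\ref{L:orienting}, applied after contracting the tree, gives a closed curve in $F_i$ that crosses each arc at most twice and cuts $F_i$ into a connected orientable surface with two or three boundary components. Enlarge the induced arc system to a filling one, and cut along one or two of its arcs so as to merge these components. We obtain an orientable subsurface $\Sigma_i$ with connected boundary and genus $\lfloor(g-1)/2\rfloor$, which each arc of $A_i$ meets in at most three components. Its complement $E_i$ in $F_i$ is connected and non-orientable. It has two boundary components, and Euler characteristic $-1$ or $-2$ according to the parity of $g$. Choose a homeomorphism $\theta\colon E_1\to E_2$ taking $\partial\Sigma_1$ to $\partial\Sigma_2$, and orient $\Sigma_1$ and $\Sigma_2$ so that $\theta$ respects the induced boundary orientations. Map $\Sigma_1$ to $\Sigma_2$ using Lemma~\ref{L:systems}, isotope $\theta$ to agree with this map on $\partial\Sigma_1$, and apply Lemma~\ref{L:small} to $\theta$. Each arc has a bounded number of components in $\Sigma_i$ and in $E_i$, so the required bound follows.

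Finally, extend the homeomorphism over the disks. View $D_2$ as a round disk. We can arrange that the two trees lie in tiny neighborhoods of two distinct points, and that the ends of the other edges run from the trees to $\partial D_2$ along straight segments. The tree edges are then not crossed, and any other pair of edges gains at most $4$ crossings.
\end{proof}

\section{Canonical systems of loops with four crossings}\label{S:canonical}

We now turn to the proof of the following theorem.

\canonical*

We construct the curves and paths of Lemma~\ref{L:lasso} one at a time. Section~\ref{S:peel} describes the invariant and the basic move, Section~\ref{S:choose} explains how to keep going, and Section~\ref{S:algo} assembles the algorithm.

\subsection{Peeling off a cross-cap}\label{S:peel}

The algorithm maintains a \emph{state} $(F,B)$. Here $F\subset N$ is a non-orientable subsurface with connected boundary and $p\in\partial F$. The components of $G\cap F$ form a filling arc system, and we call them \emph{strands}. The set $B$, called the \emph{bundle}, is either empty or a rectangle in $F\setminus\{p\}$ that meets $\partial F$ in two opposite sides, its \emph{ends}. A non-empty bundle meets at least one strand, and every strand meeting it is orienting and runs inside it from one end to the other. We require the following invariant.
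\begin{itemize}
\item[$(*)$] Each edge of $G$ contains either at most one strand, or exactly two strands. In the second case both are orienting and at least one lies in $B$.
\end{itemize}
We regard $\partial F\setminus\{p\}$ as a line, so that the feet of the strands are linearly ordered.

An arc $c$ avoiding $p$ is \emph{admissible} if it is one-sided, is disjoint from $B$, crosses no strand twice, and crosses only separating strands. Unless $F$ has genus one, we also require that $c$ is not orienting.

\textbf{Peeling move.} Let $c$ be admissible. Its feet divide the line into three consecutive intervals $P,Q,R$. Let $\gamma$ be the closed curve $c\cup Q$, pushed slightly off the boundary. It is simple and one-sided. If $B\ne\emptyset$, then $\gamma$ crosses each strand of $B$ an odd number of times, so exactly one end of $B$ lies in $Q$. Hence one of $P$ and $R$ contains no end of $B$. By symmetry, say that it is $P$. Let $\tau$ be the path that runs from $p$ alongside $P$ until it reaches $\gamma$. Remove from $F$ a thin neighborhood of $\partial F\cup c$ that contains $\gamma$ and $\tau$, pinched at $p$ so that $p$ stays on the boundary. The resulting surface $F'$ is a copy of $F$ cut along $c$, and it meets $\gamma\cup\tau$ only at $p$. It has connected boundary, and it is non-orientable with genus one less than $F$, or a disk if $F$ has genus one. The new strands fill $F'$.

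\begin{lemma}\label{L:cost}
In a peeling move, $|e\cap\gamma|+2|e\cap\tau|\le4$ for every edge $e$ of $G$.
\end{lemma}

\begin{proof}
A strand contributes $1$ if it is crossed by $c$, plus $1$ for each foot in $Q$, plus $2$ for each foot in $P$.

Suppose that $e$ contains a single strand. If $c$ does not cross it, it contributes at most $4$. If $c$ does, the strand is separating and crosses $\gamma$ an even number of times. It then has exactly one foot in $Q$, and contributes at most $1+1+2$.

Suppose that $e$ contains two strands. By $(*)$ both are orienting, so they avoid $c$ and cross $\gamma$ an odd number of times. Each therefore has exactly one foot in $Q$, and contributes at most $3$. One of them lies in $B$, so it has no foot in $P$ and contributes $1$.
\end{proof}

If $c$ crosses no strand and $F$ has genus at least two, then $(F',B\cap F')$ is again a state. Indeed, an orienting strand remains orienting in $F'$, by the characterization in terms of closed curves. This covers the case where $c$ is a parallel copy of a one-sided strand that is not orienting.

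\subsection{Finding an admissible arc}\label{S:choose}

The following two moves simplify a state without changing the topology of $F$.

\textbf{Reduction move.} If a two-sided strand has consecutive feet on the line, it cuts off a disk that contains neither $p$ nor any other strand. Remove a neighborhood of this disk from $F$. When no reduction move applies, the state has the following property.
\begin{itemize}
\item[$(**)$] No separating strand has only feet of separating strands between its two feet.
\end{itemize}
Indeed, separating strands interlace nothing, so an innermost counterexample would have consecutive feet.

\textbf{Widening move.} Suppose that $F$ has odd genus and $B\ne\emptyset$, so that the strands of $B$ are one-sided. Suppose that the two feet of a strand $x$ come immediately after the two ends of $B$ on the line, or immediately before them. Then $x$ interlaces an orienting strand, so it is one-sided. The face between $x$ and the nearest strand of $B$ is therefore a rectangle, and it does not contain $p$. In particular $x$ is orienting. Enlarge $B$ so that it contains this rectangle and $x$.

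Both moves clearly preserve $(*)$, and widening preserves $(**)$.

\begin{lemma}\label{L:neighbor}
Suppose that $F$ has odd genus at least $3$, that $B\ne\emptyset$, and that no reduction or widening move applies. Then there are a strand $y$ that is neither separating nor orienting, and an interval $M$ of the line from an end of $B$ to a foot of $y$, such that the interior of $M$ contains only feet of separating strands.
\end{lemma}

\begin{proof}
Call a strand \emph{useful} if it is neither separating nor orienting. Since $w\cdot w=1$, the orienting strands pairwise interlace. Their feet thus read $o_1\dots o_l\,o_1\dots o_l$ along the line, and the strands of $B$ form a block $o_i,\dots,o_j$.

Suppose that $j<l$. Consider the two intervals that lead from a foot of $o_j$ to the following foot of $o_{j+1}$. Their interiors contain no foot of an orienting strand. A separating strand with a foot in one of them interlaces neither $o_j$ nor $o_{j+1}$, so it has both feet in that interval. If neither interval contained a foot of a useful strand, then by $(**)$ neither would contain any foot, and a widening move would apply. So one of them contains a foot of a useful strand, and we take the one nearest to $B$. The case $i>1$ is symmetric.

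Otherwise, all orienting strands lie in $B$. The strands span $H$, which has dimension at least $3$, so a useful strand exists. The ends of $B$ leave three intervals of the line, each adjacent to an end. In one that contains a foot of a useful strand, take the first such foot seen from that end.
\end{proof}

If $y$ is one-sided, a parallel copy of it is admissible. If not, we use the following version of the concatenation move of~\cite{SS}.

\textbf{Sliding move.} Let $y$ and $M$ be as in Lemma~\ref{L:neighbor}, with $y$ two-sided. Let $c$ be the arc that runs closely along the side of $B$ adjacent to $M$, then along $M$, and then along $y$. Apply the peeling move to $c$. Let $\Delta$ be the thin region between $c$ and $B\cup M\cup y$. The new bundle $B'$ is the part in $F'$ of the union of $B$, $\Delta$ and a thin strip along $y$.

\begin{lemma}\label{L:slide}
In a sliding move, $c$ is admissible and $(F',B')$ is a state.
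\end{lemma}

\begin{proof}
The class of $c$ is $w+y$. We have $c\cdot c=w\cdot w+y\cdot y=1$, so $c$ is one-sided, and it is not orienting because $y$ is not separating. It avoids $B$ and $p$, and crosses one strand for each foot in the interior of $M$. These strands are separating, and by $(**)$ none has both feet in $M$. Thus $c$ is admissible.

After the cut, $\Delta$ is a rectangle with one side along $B$ and the opposite side on $y$. Its ends are $M$ and an interval made of a copy of $c$ and two short pieces of $\partial F$. Neither end contains $p$. Each strand $z$ crossed by $c$ is divided into a short strand $z'$, which runs through $\Delta$ from $M$ to $c$, and a second strand $z''$. So $B'$ is a rectangle avoiding $p$, traversed from end to end by the old strands of $B$, the strands $z'$, and $y$. They are all parallel to an old strand of $B$, hence orienting in $F'$.

It remains to check $(*)$ for an edge containing a crossed strand $z$. As $z$ was not orienting, it was the only strand of this edge. Every closed curve in $F'$ crosses $z$ an even number of times, so it crosses $z'$ and $z''$ with the same parity. Therefore $z''$ is orienting, like $z'$, and $z'$ lies in $B'$.
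\end{proof}

\subsection{The algorithm}\label{S:algo}

\begin{tcolorbox}
\textbf{Pre-processing.} Let $F$ be the complement of an open regular neighborhood of a spanning tree of $G$, chosen so that $p\in\partial F$. Let $B=\emptyset$.

\medskip
\textbf{Main loop.} Repeat until $F$ is a disk. An iteration ends with its peeling or sliding move.
\begin{itemize}
\item \textbf{Step 1.} Apply reduction moves as long as possible.
\item \textbf{Step 2: If the genus is even or $B=\emptyset$.} Pick a one-sided strand $x$. If $x$ is not orienting, peel along a parallel copy of $x$. Otherwise, let $B$ be a thin rectangle around $x$ and continue.
\item \textbf{Step 3.} Apply widening moves as long as possible.
\begin{itemize}
\item \textbf{Step 3.1: If the genus is one.} Peel along an arc running just outside $B$.
\item \textbf{Step 3.2: Otherwise.} Find $y$ and $M$ as in Lemma~\ref{L:neighbor}. If $y$ is one-sided, peel along a parallel copy of $y$. If it is two-sided, apply the sliding move.
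\end{itemize}
\end{itemize}
\textbf{Post-processing.} Turn the curves $\gamma$ and paths $\tau$ into loops by Lemma~\ref{L:lasso}.
\end{tcolorbox}

\begin{proof}[Proof of Theorem~\ref{T:canonical}]
Initially each edge contains at most one strand, so $(F,B)$ is a state. In Step~2 a one-sided strand exists, because the strands fill a non-orientable surface. It can be orienting only if the genus is odd. Hence Step~2 never overwrites a non-empty bundle, and Step~3 is only reached with odd genus and $B\ne\emptyset$. By Section~\ref{S:peel} and Lemma~\ref{L:slide}, each iteration peels along an admissible arc, lowers the genus by one and, except for the last, produces a state.

We obtain one-sided curves $\gamma_1,\dots,\gamma_g$ and paths $\tau_1,\dots,\tau_g$. Apart from $p$, the set $\gamma_i\cup\tau_i$ lies in the part of the surface removed in the $i$th iteration, so the hypotheses of Lemma~\ref{L:lasso} hold. By Lemma~\ref{L:cost}, each loop of the resulting canonical system crosses each edge at most $4$ times.

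We now show that an iteration takes $O(n)$ time. By $(*)$ there are at most $2n$ strands. We store $F$ with its strands as a combinatorial map, from which one traversal gives the order of the feet and the sidedness of all strands. The reduction moves are found in one scan with a stack, and each widening move takes constant time. Since the strands span $H$, a strand is orienting exactly when the other strands that it interlaces are precisely the one-sided ones. This is tested in one scan.

Likewise, a strand is separating exactly when it is two-sided and interlaces no strand. All such strands are found in two scans. Going from left to right, keep the strands of which only one foot has been seen in a doubly linked list, in order of appearance. A strand interlaces one that starts later exactly when it is not last in the list as its second foot is reached. The scan from right to left detects the remaining interlacements. To find $y$, walk from each end of $B$ in both directions to the first foot of a non-separating strand, and test these at most four candidates.

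Finally, drawing $\gamma$ and $\tau$ and cutting along $c$ take $O(n)$ time. The new crossings occur next to the feet of the strands or where $c$ crosses them, so their order along each edge of $G$ is maintained in constant time per crossing. Over the $g$ iterations, the overlay of $G$ with the loops is computed in $O(gn)$ time.
\end{proof}

\begin{remark}\label{R:lower}
Suppose that a loop of $G$ bounds a subsurface of Euler genus $d$ that does not contain $p$. A canonical system is a basis of $H_1(N;\mathbb{Z}_2)$, and its loops that avoid the subsurface are orthogonal to a subspace of dimension $d$. So at least $d$ of its loops enter the subsurface, and each of them crosses its boundary at least twice.

If $g\geq2$ and $G$ contains two loops bounding disjoint M\"obius bands, some edge is therefore crossed twice by one loop, wherever $p$ is placed. If $G$ contains $\Omega(n)$ disjoint parallel loops that divide the genus as evenly as possible, every canonical system has $\Omega(gn)$ crossings with $G$. Hence the running time in Theorem~\ref{T:canonical} is optimal for algorithms that list the crossings.
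\end{remark}

\end{document}
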